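# HIGHER TORSION INVARIANTS WITHOUT FIBRE-WISE MORSE FUNCTIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Cheeger-Müller/Bismut-Zhang theorem for the analytic torsion forms of Bismut and Lott. It holds for every smooth bundle with closed fibres and every flat complex vector bundle. The topological side is the torsion form of a Thom-Smale complex with birth-death singularities. No fibre-wise Morse function, transversality condition or parallel metric is required. In the unitary case, we obtain Goette's conjectured formula relating Bismut-Lott torsion to Igusa-Klein torsion. The main new tool removes birth-death singularities by a change of base.

Let $p\colon M\to B$ be a smooth bundle with closed fibre $X$ over a compact manifold, and let $F\to M$ be a flat complex vector bundle with fibre-wise cohomology $H\to B$. If $B$ is a point, analytic and combinatorial torsion are related by the theorems of Cheeger [C], Müller [Mü] and Bismut-Zhang [BZ]. For general $B$, one has the analytic torsion form $\mathcal T$ of Bismut and Lott [BL] and, for suitable unitary $F$, the higher Franz-Reidemeister torsion $\tau$ of Igusa and Klein [I2]. We first recall what is known about their comparison.

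Bismut and Goette [BG] computed $\mathcal T$ from a fibre-wise Morse function with a fibre-wise Smale gradient field. Goette [G1] removed the Smale condition. In [G2] he deduced a formula for $\mathcal T-\tau$, still assuming a fibre-wise Morse function. That this assumption is unnecessary was conjectured after Theorem 0.3 of [G1], see also [G3]. The assumption is a serious one. It forces $H_*(M;\mathbb Q)\to H_*(B;\mathbb Q)$ to be onto, so it fails for the Hopf fibration and for its product with any closed manifold.

Puchol, Zhang and Zhu [PZZ2] combined their gluing formula [PZZ1] with the axioms of Igusa [I4] and Ohrt. They proved the conjecture for oriented fibres and unipotent $H$ in two cases: if $F$ is trivial, or if $F$ has finite holonomy, $\pi_1(B)$ is finite and $X$ is simple. Puchol and Yan [PY] treat birth-death singularities analytically. They assume that $F$ is unitary and that a fibre-wise Thom-Smale transversality condition holds, and they compare torsions after subtracting those of the trivial bundle. They leave open both the removal of transversality and the relation to $\tau$.

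We treat the general case, with the notation and the Chern normalisation of [G1]. Thus $\mathrm{ch}^{\mathrm o}$ is the odd characteristic form of a flat bundle, $\widetilde{\mathrm{ch}}^{\mathrm o}$ is its transgression, $\psi$ is the Mathai-Quillen current, and ${}^0J(E)=\frac12\sum_{k\ge1}\zeta'(-2k)\operatorname{ch}(E)^{[4k]}$.

A *generalised Morse function* is a function $h\colon M\to\mathbb R$ whose fibre-wise critical points are non-degenerate or of birth-death type. Such functions exist on every bundle ([I1], [EM]). We associate to $h$ and $F$ a stable Thom-Smale complex $\mathbf V$, with a torsion form $T(\mathbf V)$ and a metric $g^H_V$ on $H$. We also have the closed form
$$J_h=\sum_\alpha(-1)^{\operatorname{ind}\alpha}\;{}^0J(T^sX-T^uX)|_\alpha ,$$
where $\alpha$ runs over the non-degenerate critical points in the fibre. Near the birth-death points, we choose the metrics $g^{TX}$ and $g^F$ in the standard form of Section 2.a. Other choices are covered by the variation formula of [BL].

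**0.1. Theorem.** *For every $p\colon M\to B$, every flat bundle $F$ and every generalised Morse function $h$, we have, modulo exact forms,*
$$\begin{aligned}\mathcal T\big(T^HM,g^{TX},\nabla^F,g^F\big)&-T(\mathbf V)-\widetilde{\mathrm{ch}}^{\mathrm o}\big(\nabla^H,g^H_{L_2},g^H_V\big)\\&=-\int_{M/B}\mathrm{ch}^{\mathrm o}(\nabla^F,g^F)\,(\nabla^{TX}h)^*\psi+J_h\operatorname{rk}F .\end{aligned}$$

If $h$ is Morse on every fibre, this is Theorem 0.1 of [G1]. The unitary case gives Goette's conjecture, with the classes $\mathcal T(M/B;F)$ and $\tau(M/B;F)$ defined and normalised as in [G1].

**0.2. Theorem.** *If $F$ and $H$ admit parallel metrics, then*
$$\mathcal T(M/B;F)=\tau(M/B;F)^{[\ge2]}+\int_{M/B}e(TX)\,{}^0J(TX)\operatorname{rk}F\quad\in H^*(B;\mathbb R).$$

We do no analysis near birth-death points. Instead we show that the obstruction noted above is the only homological obstruction to a fibre-wise Morse function. Call two generalised Morse functions *concordant* if they are the ends of one over $B\times[0,1]$.

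**0.3. Theorem.** *Let $X$ be connected of dimension $n\ge2d+3$, let $h$ be a generalised Morse function, and let $\xi\in H_d(B;\mathbb Q)$. The following are equivalent.*

1. *The class $\xi$ lies in the image of $H_d(M;\mathbb Q)$.*
2. *There is a map $f\colon B'\to B$ from a closed oriented $d$-manifold such that $f_*[B']$ is a non-zero multiple of $\xi$, and $f^*h$ is concordant to a fibre-wise Morse function.*

The obstruction itself is then removed by cutting and pasting. The deep inputs to Theorem 0.1 are its Morse case [G1] and the gluing formula for $\mathcal T$. Theorem 0.2 also uses the properties of Igusa's construction listed in Section 4.c. We do not treat equivariant torsion, and we do not prove the transfer index conjecture of [BuG].

Several ideas are borrowed. Characterising Thom-Smale complexes by filtered equivalences, and following a dead pair of critical points as a "ghost", go back to Igusa and Klein [I2]. Cutting and pasting is the method of [I4] and [PZZ2]. Torsion forms are extended across birth-death points in [G2] and [PY]. Lemma 3.1 is in the spirit of the group completion theorem [McS].

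Section 1 treats the torsion of stable complexes, and Section 2 constructs $\mathbf V$. Section 3 proves Theorem 0.3 and deduces a vanishing principle. Section 4 applies this principle to Theorems 0.1 and 0.2. Bases may have corners, and flat bundles have constant rank.

## 1. Stable Thom-Smale complexes

We extend the torsion forms of [G1] to complexes whose rank may jump, and prove that they are additive.

**1.a. Torsion forms.** Recall Definitions 2.35 and 2.46 of [G1]. A family Thom-Smale complex with adapted metric is locally an orthogonal sum $V$ of graded flat Hermitian bundles $V_\alpha$. It carries functions $h_\alpha$ and a flat superconnection $A=\nabla^V+a$ of total degree 1, such that $a$ strictly increases the value of $h_\alpha$. Its torsion form $T$ is natural and additive for orthogonal sums. By [G1], Theorem 2.48,
$$dT=\mathrm{ch}^{\mathrm o}(\nabla^V,g^V)-\mathrm{ch}^{\mathrm o}(\nabla^H,g^H_V),\tag{1.1}$$
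where $g^H_V$ is the Hodge metric on the cohomology of the degree zero part $a_0$. The form $T$ depends continuously on parameters as long as $H$ has constant rank, because the estimates (2.30) and (2.45) of [G1] are then locally uniform. For an exact sequence of flat bundles, $T$ is the torsion form of [BL].

A complex is *elementary* if $V=V_\alpha\oplus V_{\alpha'}$ and $a\colon V_\alpha\to V_{\alpha'}$ is a parallel isometry of degree 1.

**1.2. Lemma.** *The torsion form of an elementary complex is zero.*

*Proof.* Let $\omega=(g^V)^{-1}\nabla^Vg^V$. The operator (2.42) of [G1] has the form $\frac12\omega+u\,dh^V+v(a^*-a)$ with functions $u$, $v$, and $\omega$ anticommutes with the other two terms. Its square is therefore $\frac14\omega^2-v^2$ plus an off-diagonal multiple of the one-form $d(h_{\alpha'}-h_\alpha)$. This last term has square zero, so it does not contribute to the supertraces defining $T$. Since $\operatorname{tr}\omega^{2k}=0$ for $k>0$, the form $T$ has degree 0. It vanishes by the last formula of [G1], Theorem 2.48. □

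**1.3. Definition.** A *stable complex* $\mathbf V$ over $B$ consists of the following data.

- A local diffeomorphism $Q\to B$ with finite fibres, a graded flat Hermitian bundle $\widehat V\to Q$, and a bounded *order function* on $Q$. Near $b\in B$, the sheets through the points of $Q_b$ define a bundle $V^b=\bigoplus_{\alpha\in Q_b}V_\alpha$.
- For each $b$, a germ $A^b$ of a superconnection making $V^b$ a family Thom-Smale complex.

For all $b'$ near $b$, we require that $(V^{b'},A^{b'})$ be the sum of $(V^b,A^b)$ and of elementary complexes on pairs of the remaining sheets.

By Lemma 1.2, the local torsion forms define a smooth form $T(\mathbf V)$ on $B$. Likewise $\mathrm{ch}^{\mathrm o}(\nabla^V,g^V)$ and $(H,\nabla^H,g^H_V)$ are globally defined, and (1.1) holds. For any metric $g^H$ put
$$T(\mathbf V;g^H)=T(\mathbf V)+\widetilde{\mathrm{ch}}^{\mathrm o}(\nabla^H,g^H,g^H_V)\quad\in\Omega^*(B)/d\Omega^*(B).$$

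Consider a *concordance*, that is, a stable complex over $B\times[0,1]$. If its form $\mathrm{ch}^{\mathrm o}(\nabla^V,g^V)$ is pulled back from $B$, then both ends have the same $T(\,\cdot\,;g^H)$ by Stokes' theorem. In particular, $T(\mathbf V;g^H)$ does not depend on the order function. For the same reason, the class of a natural closed form does not depend on auxiliary data taken from a convex set.

**1.b. Additivity.** Suppose that $Q=Q_+\sqcup Q_-$, that each elementary pair in Definition 1.3 lies in one of the two parts, and that $A$ preserves $V_+$. We obtain a subcomplex $\mathbf V_+$, a quotient $\mathbf V_-$, and an exact sequence of flat bundles
$$\mathcal H\colon\quad\cdots\to H^k_+\to H^k\to H^k_-\xrightarrow{\ \partial\ }H^{k+1}_+\to\cdots .$$
Choose metrics on these bundles. Let $T_{\mathcal H}$ be the torsion form of $\mathcal H$, graded so that $dT_{\mathcal H}=\mathrm{ch}^{\mathrm o}(H_+)+\mathrm{ch}^{\mathrm o}(H_-)-\mathrm{ch}^{\mathrm o}(H)$. The next result is related to the formulas for filtered complexes in [Ma] and [G2].

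**1.4. Proposition.** *Modulo exact forms,*
$$T(\mathbf V;g^H)=T(\mathbf V_+;g^{H_+})+T(\mathbf V_-;g^{H_-})+T_{\mathcal H}.$$

*Proof.* The difference of the two sides is closed by (1.1). Its class $\varepsilon(\mathbf V)$ is therefore independent of all metrics.

*Step 1. If $\mathbf V_+$ or $\mathbf V_-$ is acyclic, then $\varepsilon(\mathbf V)=0$.* Multiply the component $V_-\to V_+$ of $A$ by $s\in[0,1]$. For $s>0$, the resulting complexes are isomorphic by rescaling $V_-$, so $\varepsilon$ is constant. The cohomology has constant rank for $s\in[0,1]$, so $\varepsilon$ is continuous at $s=0$. There the complex is a direct sum, and $\varepsilon=0$.

*Step 2. Reduction to the cohomology.* Let $a_0^\pm$ be the differentials of $V_\pm$. Hodge theory for $a_0^+\oplus a_0^-$ gives the inclusion $\iota$ of $U=H_+\oplus H_-$, the projection $P$ onto $U$, and a contracting homotopy $G$ on the complement. Put $D=A-a_0^+\oplus a_0^-$. Each term of $GD$ raises the form degree or maps $V_-$ to $V_+$, so $GD$ is nilpotent. By the homological perturbation lemma,
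$$A^U=PD(1+GD)^{-1}\iota\qquad\text{and}\qquad\phi=(1+GD)^{-1}\iota$$
are a flat superconnection on $U$ and an $\Omega^*(B)$-linear quasi-isomorphism $U\to V$. These formulas respect elementary summands, so they are globally defined. The map $\phi$ induces quasi-isomorphisms $\phi_\pm\colon U_\pm=H_\pm\to V_\pm$.

The superconnection $A^U$ is the sum of $\nabla^{H_+}\oplus\nabla^{H_-}$, of $\partial$, of terms within $H_\pm$ that lower the degree, and of terms $H^k_-\to H_+^{k+1-j}$ with $j\ge1$. So $U$ is a family Thom-Smale complex. As order function we take minus the degree, plus a large constant on $H_+$.

The mapping cylinder $U[1]\oplus U\oplus V$ is a stable complex if we put $U[1]$ below the other summands. It contains $\mathbf V$ with acyclic quotient $\operatorname{Cone}(\mathrm{id}_U)$, and it contains $U$ with acyclic quotient $\operatorname{Cone}(\phi)$. Identifying cohomology by $\phi$, Step 1 gives
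$$T(\mathbf V;g^H)-T(U;g^H)=T(\operatorname{Cone}\phi)-T(\operatorname{Cone}\mathrm{id}_U).$$
The same holds for $\phi_\pm$. By Step 1 again, the torsion of each cone is the sum of the torsions of its $+$ and $-$ parts. Hence $\varepsilon(\mathbf V)=\varepsilon(U)$.

*Step 3. We have $\varepsilon(U)=0$.* Choose smooth complements to the flat subbundles $\ker\partial\subset H^k_-$ and $\operatorname{im}\partial\subset H^{k+1}_+$. Define a weight $w$ by

- $w=-3k+1$ on $\ker\partial$, and $w=-3k$ on its complement;
- $w=-3k$ on $\operatorname{im}\partial$, and $w=-3k-1$ on its complement.

The map $\partial$ and the block diagonal part of the connection preserve $w$. All other terms of $A^U$ increase it. So $s^wA^Us^{-w}$ extends smoothly to $s=0$, with cohomology of constant rank. As in Step 1, we may compute $\varepsilon(U)$ at $s=0$. There $U$ is a sum of flat bundles with zero differential and of parallel isomorphisms. For metrics making the latter isometric, all terms of $\varepsilon$ vanish by Lemma 1.2. □

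## 2. The complex of a generalised Morse function

We construct $\mathbf V$ together with a filtered integration map. No transversality is needed, since existence and uniqueness reduce to the acyclicity of a complex of fine sheaves.

In this section, the fibres may have boundary $\partial_0X\sqcup\partial_1X$. We then assume that $\partial_0M$ and $\partial_1M$ are regular levels at which $h$ is minimal and maximal, respectively. All forms on $M$ vanish to infinite order along $\partial_0M$.

**2.a. Charts.** Let $C$ be the fibre-wise critical set, let $\Sigma\subset C$ be the compact set of birth-death points, and let $C^\circ=C\setminus\Sigma$. At a point of $\Sigma$, the Hessian has a one-dimensional kernel on which the third derivative does not vanish.

A *chart* for $h$ consists of a submanifold $Z\supset\Sigma$ on which $p$ is a local diffeomorphism, and of a fibre-wise tubular neighbourhood of $Z$. This neighbourhood has coordinates $y\in Z$ and $(z,x^-,x^+)\in\mathbb R\oplus E^-_y\oplus E^+_y$, for Euclidean bundles $E^\pm\to Z$, such that
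$$h=q(y,z)-|x^-|^2+|x^+|^2,\qquad\partial_z^2q(y,0)=0,\qquad\partial_z^3q>0.\tag{2.1}$$

Charts exist. Near $\Sigma$, choose a subbundle $E\subset TX$ of corank one that is complementary to the kernel of the Hessian along $\Sigma$. The equation $dh|_E=0$ defines a family of curves. The Morse lemma with parameters, applied in the directions of $E$, gives the quadratic part of (2.1). Choose a vector field $\partial_z$ along the curves with $\partial_z^3h>0$, and put $Z=\{\partial_z^2h=0\}$.

We regard the germ of a chart along $\Sigma$ as part of $h$. Put $t(y)=-\partial_zq(y,0)$, so that $\Sigma=\{t=0\}$. Near $\Sigma$, there is no critical point over $y$ if $t(y)<0$. If $t(y)>0$, there are two, at $x=0$ and $z=z_\pm$ with $z_-<0<z_+$. The point $\alpha$ at $z_+$ has index $\operatorname{rk}E^-$, and the point $\alpha'$ at $z_-$ has index $\operatorname{rk}E^-+1$. We do not assume that 0 is a regular value of $t$.

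Near $\Sigma$, we take $g^{TX}$ to be the Euclidean metric of the chart, and $g^F$ to be parallel along the fibres.

**2.b. Models.** Let $\mathcal D$ be the sheaf on $B$ of continuous $\Omega^*_B$-linear maps from $F$-valued forms on $M$ to forms on $B$. Its sections are smooth families of fibre-wise currents. It is a bounded complex of fine sheaves. A germ at $b$ *lies below* $u\in\mathbb R$ if, for some $u'<u$, it annihilates all forms that vanish on $\{h<u'\}$. These germs form a subcomplex $\mathcal D_b^{<u}$.

**2.2. Lemma.** *The cohomology of $\mathcal D_b^{<u}$ is naturally dual to $H^*(X_b\cap\{h<u\},\partial_0X_b;F)$.*

*Proof.* Take $u'<u$ above all critical values of $h|_{X_b}$ that are smaller than $u$. Over a small ball $O$, the set $\{h\le u'\}$ is a product $O\times X'$. The de Rham complex of $(X',\partial_0X)$ is continuously homotopy equivalent to its cohomology. So the functionals on $\Omega^*(O\times X';F)$ form a complex homotopy equivalent to $\Omega^*(O)\otimes H^*(X',\partial_0X;F)^*$. Apply the Poincaré lemma and pass to the limit. □

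On $C^\circ$, let $\widehat V=F\otimes o(T^uX)$, graded by the index. For $\alpha\in C^\circ$, let $\Theta_\alpha\in V_\alpha\otimes\mathcal D_b$ be integration over the local unstable discs of $-\nabla^{TX}h$, against a cut-off function equal to 1 near $\alpha$. Modulo germs below $h(\alpha)$, it is a cycle and does not depend on the cut-off function.

Fix a function $\chi$ supported in the chart and equal to 1 near $\Sigma$. For a pair $\alpha,\alpha'$ over $y$ near $\Sigma$, set
$$\Lambda_{\alpha'}\omega=\int_{\{z\le z_+,\ x^+=0\}}\chi\,\omega,\qquad a\Lambda_\alpha=\Lambda_{\alpha'}d-\nabla\Lambda_{\alpha'}.\tag{2.3}$$
Here $a\colon V_\alpha\to V_{\alpha'}$ is the parallel isometry given by parallel transport and the boundary orientation. Then $(\Lambda_\alpha,\Lambda_{\alpha'})$ is a cochain map to an elementary complex, which we call the *standard pair*. By Stokes' theorem and (2.1), $\Lambda_\alpha-\Theta_\alpha$ lies below $h(\alpha)$, and $\Lambda_{\alpha'}-\Theta_{\alpha'}$ lies below $h(\alpha')$.

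**2.4. Definition.** A *model* is a stable complex $\mathbf V$ on $\widehat V\to C^\circ$ with order function $h$, together with germs of continuous $\Omega^*(B)$-linear cochain maps $I^b\colon\Omega^*(M;F)\to\Omega^*(B;V^b)$ of degree 0, such that

1. $I^b_\alpha-\Theta_\alpha$ lies below $h(\alpha)$ for all $\alpha\in C^\circ_b$;
2. for $b'$ near $b$, the pair $(A^{b'},I^{b'})$ is the sum of $(A^b,I^b)$ and of the standard pairs born from the birth-death points of $X_b$.

Models pull back along smooth maps of the base.

**2.5. Proposition.** *Models exist, and $I$ identifies $H$ with the cohomology of $\mathbf V$ as a flat bundle. Any two models for the same data are concordant, compatibly with this identification.*

*Proof.* Fix $b$, and let $V_{<u}$ be the quotient of $V^b$ belonging to the critical points below $u$. Suppose that $(A,I)$ is defined on $V_{<u}$ and satisfies condition (1). Then composition with $I$ is a quasi-isomorphism
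$$\Omega^*_b\otimes(V_{<u})^*\longrightarrow\mathcal D_b^{<u}.\tag{2.6}$$
To see this, filter both sides by the critical values. By Lemma 2.2 and Morse theory, the cohomology of each graded piece on the right is freely generated by the components of the $\Theta_\alpha$ at that level. Birth-death points contribute nothing. The same filtration shows that $I$ is a quasi-isomorphism on each fibre. It respects the Gauß-Manin connections because it is an $\Omega^*(B)$-linear cochain map.

*Local existence.* We use induction over the critical values. If $h(\alpha)=u$, then $\nabla\Theta_\alpha-\Theta_\alpha d$ is a cycle below $u$. By (2.6), there are a cycle $a_\alpha\in\Omega^*_b\otimes\operatorname{Hom}(V_{<u},V_\alpha)$ and a germ $R_\alpha$ below $u$ such that $I_\alpha=\Theta_\alpha+R_\alpha$ satisfies
$$\nabla I_\alpha+a_\alpha I=I_\alpha d.$$
Adding the rows $a_\alpha$ and $I_\alpha$ extends $(A,I)$ past the level $u$. The cycle condition on $a_\alpha$ says that $A$ remains flat. This defines $(A^b,I^b)$. Triangularity and condition (1) are open conditions on $b$. Adding standard pairs therefore gives a model near $b$.

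*Comparison.* Let $(A_0,I_0)$ and $(A_1,I_1)$ be models over an open set. Consider the following two sheaves.

- The stalk $\mathcal N_b$ consists of the $\operatorname{End}V^b$-valued forms whose component $V_\beta\to V_\alpha$ vanishes unless $h(\beta)<h(\alpha)$ at $b$. The differential is $\nu\mapsto A_1\nu-(-1)^{|\nu|}\nu A_0$.
- The stalk $\mathcal K_b$ is $\bigoplus_{\alpha\in C_b^\circ}V_\alpha\otimes\mathcal D_b^{<h(\alpha)}$. The differential is $K\mapsto A_1K-(-1)^{|K|}Kd$.

In both cases, germs are continued to nearby points by zero on the new pairs. By condition (2), these are bounded complexes of fine sheaves, and $\nu\mapsto\nu I_0$ is a cochain map $\mathcal N\to\mathcal K$. Filtering a stalk by the target index $\alpha$ and using (2.6), we see that this map is a quasi-isomorphism. So the sections of its cone form an acyclic complex.

Both models contain the same standard pairs, so $(A_1-A_0,I_1-I_0)$ is a section of this cone. It is a cycle. Hence there are sections $\nu$ of degree 0 and $K$ of degree $-1$ with
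$$A_1(1+\nu)=(1+\nu)A_0,\qquad I_1=(1+\nu)I_0+A_1K+Kd.$$
For any function $\rho$ on the base, put
$$A_\rho=(1+\rho\nu)A_0(1+\rho\nu)^{-1},\qquad I_\rho=(1+\rho\nu)I_0+A_\rho\,\rho K+\rho K\,d.$$
This is a model. It agrees with the two given models on open sets where $\rho=0$ and $\rho=1$, respectively. So local models can be patched over a finite cover of $B$. Taking for $\rho$ the coordinate of $[0,1]$ gives the concordance. □

*2.7. Remark.* If $h$ is fibre-wise Morse and the metrics are as in [G1], Proposition 1.10, then the pair $(A',I)$ constructed there is a model. This is the content of formulas (1) and (2) in [G1], Theorem 1.61.

*2.8. Remark.* Let 0 be a regular value of $h$ on every fibre, and let $M_\pm=\{\pm h\ge0\}$. By condition (1), $I$ maps forms vanishing on $M_-$ to the subcomplex $\mathbf V_+$ of critical points in $M_+$. So $\mathbf V_+$ and the quotient $\mathbf V_-$ are models for $M_+$ and $M_-$. The sequence $\mathcal H$ of Section 1.b is the cohomology sequence of the pair $(M,M_-)$.

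## 3. Removing birth-death singularities

The critical points of a given index cover the base only partially, because sheets end where they die. We complete them to a covering after a change of base. Along the added sheets, we then keep the dying pairs alive.

**3.a. Completing a partial covering.**

**3.1. Lemma.** *Let $B$ be a closed oriented $d$-manifold, and let $\Gamma\to B$ be a smooth bundle with connected fibres and a section. Let $P^+\to B$ be a local diffeomorphism with a lift $\lambda\colon P^+\to\Gamma$, and let $P\subset P^+$ be compact. Then there exist*

1. *a closed oriented $d$-manifold $B'$ and a map $f\colon B'\to B$ such that $f_*[B']$ is a non-zero multiple of $[B]$;*
2. *a finite covering $S\to B'$ that contains a neighbourhood of $f^*P$ in $f^*P^+$ as an open subset;*
3. *a lift $S\to f^*\Gamma$ that agrees with $\lambda$ near $f^*P$.*

*Proof.* Replace $\Gamma$ by $\Gamma\times\mathbb R^l$ and shrink $P^+$. We may then assume that $\lambda$ is an embedding and that the fibres $\Gamma_b$ have dimension at least $d+3$. A fibre-wise tubular neighbourhood gives disjoint closed discs $D_x\subset\Gamma_b$ around the points $\lambda(x)$, for $x\in P^+_b$. The cardinalities $k_b=|P_b|$ are bounded. Fix $\ell\ge d+\max k_b$.

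Let $\mathcal C\to B$ be the bundle of unordered configurations of $\ell$ distinct points in the fibres of $\Gamma$. It has a section, obtained from the section of $\Gamma$ and $\ell$ points of $\mathbb R^l$. Let $\mathcal O\subset\mathcal C$ consist of the configurations which, for each $x\in P_b$, have exactly one point in the interior of $D_x$ and none on its boundary. This set is open because $P$ is compact.

We claim that
$$H_j(\mathcal C_b,\mathcal O_b;\mathbb Q)=0\qquad\text{for } j\le d.\tag{3.2}$$
The space $\mathcal O_b$ is a product of discs with the space of $\ell-k_b$ points in $\Gamma_b\setminus\bigcup_{x\in P_b} D_x$. In degrees at most $d$, removing these discs or the diagonals does not affect rational homology. So in these degrees, the inclusion $\mathcal O_b\to\mathcal C_b$ induces the map of graded symmetric powers
$$\operatorname{Sym}^{\ell-k_b}H_*(\Gamma_b;\mathbb Q)\longrightarrow\operatorname{Sym}^{\ell}H_*(\Gamma_b;\mathbb Q)$$
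given by multiplication with $[\mathrm{pt}]^{k_b}$. Since $\Gamma_b$ is connected, this is an isomorphism in degrees at most $\ell-k_b$. This proves (3.2).

The map $\mathcal O\to B$ need not be a fibration, so we pass to the closed complement $\mathcal Z=\mathcal C\setminus\mathcal O$. Let $e=\dim\mathcal C_b$, and let $o$ be the rational orientation sheaf of $\mathcal C$. By duality, (3.2) says that $H^v_c(\mathcal Z_b;o)=0$ for $v\ge e-d$. These groups are the stalks of the direct images with compact support under $\mathcal Z\to B$. As $\dim B=d$, the Leray spectral sequence gives $H^v_c(\mathcal Z;o)=0$ for $v\ge e$. By duality on $\mathcal C$, we get $H_d(\mathcal C,\mathcal O;\mathbb Q)=0$.

Hence $H_d(\mathcal O;\mathbb Q)\to H_d(\mathcal C;\mathbb Q)\to H_d(B;\mathbb Q)$ is onto. By Thom's theorem, a non-zero multiple of $[B]$ is represented by a smooth map $B'\to\mathcal O$ from a closed oriented manifold. Let $S\subset f^*\Gamma$ be the tautological covering. For $x$ near $f^*P$, send $x$ to the unique point of $S$ in $D_x$. This is the open embedding in (2). Moving these points to the centres of their discs, with a cut-off away from $f^*P$, gives (3). □

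**3.b. Proof of Theorem 0.3.** If (2) holds, the critical set of the Morse function is a finite covering of $B'$ that lifts to $M$. This implies (1).

Assume (1). By Thom's theorem, we may replace $B$ by a closed oriented $d$-manifold mapping to $M$. So we may assume that $\xi=[B]$ and that $p$ has a section.

Let $\Sigma_i\subset\Sigma$ be the part where $\operatorname{rk}E^-=i$. Suppose that $i\le\frac{n-1}2$ and that $\Sigma_j$ is empty for all $j<i$. We will remove $\Sigma_i$ by a change of base and a concordance, without changing the other $\Sigma_j$. Induction then removes all $\Sigma_i$ with $i\le\frac{n-1}2$. The same argument for $-h$ removes the rest.

*Step 1. Completing the sheets of index $i$.* Since $\Sigma_{i-1}$ is empty, the union of $\Sigma_i$ and of the non-degenerate critical points of index $i$ is compact. Near $\Sigma_i$, these critical points form the graph $z=z_+(y)$ over $\{t>0\}\subset Z$. Replace it by the graph $z=\kappa(t)z_+(y)$, where $\kappa=0$ for $t\le t_1$ and $\kappa=1$ for $t\ge2t_1$, with $t_1>0$ small. Continue this graph by $Z$ slightly into $\{t\le0\}$.

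We obtain a submanifold $P^+\subset M$ that is locally diffeomorphic to $B$ and agrees with $Z$ near $\Sigma_i$. Removing the part $\{t<0\}$ leaves a compact set $P$. The bundles $T^uX$ and $E^-$ lift $P^+$ to the Grassmann bundle $\Gamma=\operatorname{Gr}_i(TX)$. The fibres of $\Gamma\to B$ are connected. It has a section because $p$ has one and $n-i\ge d$.

Apply Lemma 3.1, and write $B$ again for the new base. Put $G=S\setminus P$. Then $\overline G=G\cup\Sigma_i$ is compact, and near $\Sigma_i$ the set $G$ is the part $\{t<0\}$ of $Z$. We have a map $S\to M$ over $B$, and along it a subbundle $E^-\subset TX$ of rank $i$.

*Step 2. Extending the chart along $G$.* All choices in this step are relative to a neighbourhood of $\Sigma_i$. Since $n>d$, a small vertical perturbation embeds a compact neighbourhood $Z'$ of $\overline G$ in $M$, with $G$ disjoint from the critical set. The pair $(\operatorname{Gr}_i(\mathbb R^n),\operatorname{Gr}_i(\mathbb R^{n-1}))$ is $(n-i-1)$-connected, and $n-i-1>d$. So we can deform $E^-$ into the vertical kernel of $dh$ along $G$. Let $E^+$ be a complement in this kernel.

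With a partition of unity, extend the coordinates $x=(x^-,x^+)$ to a neighbourhood of $Z'$. We require that $x$ vanish on $Z'$, and that $dx$ be the identity on $E^-\oplus E^+$. In the same way, extend $q$ subject to the convex conditions
$$q(y,0)=h(y),\qquad\partial_z^2q(y,0)=0,\qquad\partial_z^3q>0,\qquad\partial_zq(y,0)>0\ \text{ for }y\in G.$$
Near $G$, the equation $q(y,z)=h+|x^-|^2-|x^+|^2$ defines a function $z$ that extends the old one, and $(z,x)$ are fibre-wise coordinates. After shrinking $Z'$, we thus have (2.1) on a tube $\{y\in Z',\ |z|\le\eta,\ |x|\le\eta\}$. Here $t<0$ on $G$, $t=0$ on $\Sigma_i$, and $t>0$ on $Z'\setminus\overline G$.

*Step 3. Creating the pairs.* Choose a compactly supported function $\rho$ on $\mathbb R$ with $\rho'(u)=1-u^2$ on $[-1,1]$ and $\rho'\le0$ elsewhere. Let $\mu(x)$ be supported in $\{|x|<\eta\}$ and equal to 1 for $|x|\le\eta/2$. Fix $r_0>\max(-t)$, and let $w>0$ be small.

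For $y\in\overline G$, we have $\partial_zq>0$ whenever $z\ne0$. So there is a function $r\colon Z'\to[0,r_0]$, supported in the interior of $Z'$, such that

- $t+r>0$ everywhere;
- $\partial_zq>0$ for $y\in\operatorname{supp}r$ and $w\le|z|\le\eta$.

For $s\in[0,1]$, put
$$h_s=h-s\,r(y)\,\mu(x)\,w\,\rho(z/w).\tag{3.3}$$
If $w$ is small, the change is supported inside the tube. Its $x$-derivative is $O(w)$, while that of $h$ has norm $2|x|$. So all critical points in the tube have $x=0$.

Let $y\in\operatorname{supp}r$ and $x=0$. For $|z|\ge w$, we have $\partial_zh_s\ge\partial_zq>0$. For $|z|\le w$,
$$\partial_zh_s=\partial_zq-s\,r\,(1-z^2/w^2).$$
This is strictly convex in $z$, with minimum $-(t+sr)$ at $z=0$. Thus $(h_s)$ is a generalised Morse function over $B\times[0,1]$, with the same coordinates as a chart. Since $t+r>0$, all critical points of $h_1$ in the tube are non-degenerate. This removes $\Sigma_i$. □

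**3.c. A vanishing principle.** For even $m$, fix a Morse function $\varphi\colon S^m\to[-1,1]$ with two critical points, of values $\pm1$.

**3.4. Theorem.** *Let $\delta$ assign a class in $H^*(B;\mathbb R)$ to each bundle $M\to B$ with closed fibres, flat bundle $F$ and generalised Morse function $h$. Assume the following.*

1. *The class $\delta$ is natural under pull-back.*
2. *It vanishes if $h$ is fibre-wise Morse.*
3. *Let $M_-,M_-'$ carry functions $\le0$, and let $M_+,M_+'$ carry functions $\ge0$. Suppose that all four have the same boundary, which is the regular level 0, and that their flat bundles agree there. Then*
$$\delta(M_-\cup M_+)+\delta(M_-'\cup M_+')=\delta(M_-\cup M_+')+\delta(M_-'\cup M_+).$$
4. *For even $m>0$ and $c>\max|h|$, we have $\delta(M\times S^m,h+c\varphi)=2\,\delta(M,h)$.*

*Then $\delta=0$. The same holds if $\delta$ is defined only for unitarily flat $F$.*

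*Proof.* By (1) and Thom's theorem, we may assume that $B$ is closed and connected. Property (1) also implies invariance under concordance. By (2) and Theorem 0.3, $\delta$ therefore vanishes for every $F$ and $h$ on any bundle that has a section and connected fibres of dimension at least $2\dim B+3$.

Embed $B$ in $\mathbb R^m$, with $m\ge2\dim B+4$ even. Let $\pi\colon O\to B$ be a closed tubular neighbourhood, and put $N_0=\pi^*M$. The bundle $F$ pulls back to $N_0$ and extends to its double. Take connected sums in the second half of the double if necessary. We get a closed connected manifold $N\supset N_0$ with a flat bundle, which is unitary if $F$ is.

For $b\in B$ and small $v\in\mathbb R^m$, parallel transport in $M$ along $s\mapsto\pi(b+sv)$ identifies $X_b$ with the fibre of $N_0$ over $b+v$. This gives an embedding of codimension 0 over $B$,
$$M\times D^m\hookrightarrow B\times N,$$
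which is compatible with the flat bundles. Let $W\to B$ be the closure of its complement. The fibres of $W$ are connected because $m\ge2$. A point of $N\setminus N_0$ gives a section. By the relative form of Igusa's theorem [I1], $W$ carries a generalised Morse function $k\le0$ whose regular level 0 is $\partial W$.

The function $h+c\varphi$ on $M\times S^m$ has 0 as a regular value. Let $M_\pm$ be the two halves. Both are diffeomorphic to $M\times D^m$, compatibly on their common boundary. Apply (3) with $M_-'=(W,k)$ and $M_+'=(W,-k)$. The bundles $M_-\cup M_+'$ and $M_-'\cup M_+$ are copies of $B\times N$, and $M'_-\cup M'_+$ is the double of $W$. By the first paragraph, $\delta$ vanishes on all three. Hence $2\delta(M,h)=\delta(M_-\cup M_+)=0$. □

## 4. The comparison theorems

We show that the error in Theorem 0.1 is a cohomology class satisfying the hypotheses of Theorem 3.4. The same principle then compares $\mathbf V$ with Igusa's complex.

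**4.a. The local terms.** Let $\theta$ be a closed form on $M$ that is locally a pull-back from $B$ near $\Sigma$. The form $\psi$ has degree $n-1$, where $n=\dim X$. So near $\Sigma$, the form $\theta\,(\nabla^{TX}h)^*\psi$ has no component of vertical degree $n$. We may therefore omit a neighbourhood of $\Sigma$ from the integral
$$L(\theta)=\int_{M/B}\theta\,(\nabla^{TX}h)^*\psi .$$
It is a smooth form on $B$, and
$$(-1)^{\deg\theta}\,dL(\theta)=\int_{M/B}\theta\,e(\nabla^{TX})-\sum_{\alpha}(-1)^{\operatorname{ind}\alpha}\,\theta|_\alpha .\tag{4.1}$$

To check this near $b$, insert a factor $1-\kappa$, where $\kappa$ is a cut-off function equal to 1 near the birth-death points of $X_b$. Then apply formula (3.5) of [G1]. The error is $\theta$ times the fibre integral of $\kappa\,e(\nabla^{TX})+d\kappa\,(\nabla^{TX}h)^*\psi$. This integral is the total index of $\nabla^{TX}h$ in the support of $\kappa$, which is zero.

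To define $J_h$, choose connections on $T^sX$ and $T^uX$ over $C^\circ$. Near $\Sigma$, let them be induced by connections on $E^\pm\to Z$ and by the trivial connection on $\mathbb R\partial_z$. Since ${}^0J$ has no term of degree 0, the contributions of $\alpha$ and $\alpha'$ cancel. So $J_h$ is smooth and closed.

Choose a model $\mathbf V$, and put $\theta=\mathrm{ch}^{\mathrm o}(\nabla^F,g^F)$. By [BL], we have $d\mathcal T=\int_{M/B}e(\nabla^{TX})\theta-\mathrm{ch}^{\mathrm o}(\nabla^H,g^H_{L_2})$. Together with (1.1) and (4.1), this shows that
$$\delta(M,F,h)=\mathcal T-T(\mathbf V;g^H_{L_2})+L(\theta)-J_h\operatorname{rk}F\tag{4.2}$$
is closed. By Proposition 2.5, its class does not depend on the model. Interpolation over $B\times[0,1]$ shows that it does not depend on $T^HM$, the metrics, the connections or $\chi$ either.

**4.b. Proof of Theorem 0.1.** We have to show that $\delta=0$. The class $\delta$ is natural. If $h$ is fibre-wise Morse, it vanishes by Remark 2.7 and Theorem 0.1 of [G1]. Over a point, (3.3) with $G=\emptyset$ deforms any $h$ into a Morse function, so $\delta$ vanishes in degree 0. From now on we work in positive degrees and modulo exact forms. It remains to check properties (3) and (4) of Theorem 3.4.

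*Property (3).* Choose $T^HM$, $g^{TX}$ and $g^F$ of product form on a collar of the common boundary, with $h$ as collar coordinate. We use the gluing formula of Puchol, Zhang and Zhu [PZZ1], in the version with absolute and relative boundary conditions proved in [Z] and [Y]. For any flat bundle and such product data, it states that
$$\mathcal T(M_-\cup M_+)=\mathcal T_{\mathrm{abs}}(M_-)+\mathcal T_{\mathrm{rel}}(M_+)+T_{\mathcal H}.$$
Here $\mathcal H$ is the cohomology sequence of the pair $(M_-\cup M_+,M_-)$, with its $L_2$-metrics.

By Remark 2.8 and Proposition 1.4, $T(\mathbf V;g^H_{L_2})$ splits in the same way, with the same term $T_{\mathcal H}$. By Proposition 2.5, the torsion of $\mathbf V_\pm$ depends only on $M_\pm$ and its data. The last two terms of (4.2) are local. So $\delta(M_-\cup M_+)$ is the sum of a term depending only on $M_-$ and a term depending only on $M_+$. This gives (3).

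*Property (4).* Take $g^F$ parallel along the fibres near all of $C$. Use product data on $M\times S^m$, where the metric on $S^m$ is Euclidean in Morse coordinates for $c\varphi$ near the poles. We show that each term of (4.2) doubles.

The heat operator of the product factorises. The supertrace defining $\mathcal T$ is thus $\chi(S^m)=2$ times that of $M$, plus a term of degree 0. The form $J_h$ doubles because ${}^0J$ vanishes on trivial bundles.

Let $(A,I)$ be a model for $M$. Compose $I$ with restriction to the minimum of $\varphi$, and with integration over $S^m$. Together these give a cochain map to $\mathbf V\oplus\mathbf V[-m]$, and it satisfies Definition 2.4 (1) for $h+c\varphi$. On the pairs at the maximum of $\varphi$, the functional (2.3) differs from our $\alpha'$-component by a term $R$, which lies below the level of $\alpha$. Let $K$ have the single component $K_\alpha=\kappa\,a^{-1}R$, where $\kappa$ is a cut-off function equal to 1 near $\Sigma$. Adding $AK+Kd$ to the cochain map makes these pairs standard and leaves the superconnection unchanged. So $\mathbf V\oplus\mathbf V[-m]$ is a model. An even shift of degrees does not change $T$. The $L_2$-metrics on the two copies of $H$ are constant multiples of $g^H_{L_2}$, which matters only in degree 0. So the second term of (4.2) doubles.

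Finally, $\theta$ is locally a pull-back from $B$ near $C\times S^m$. We may therefore compute $L(\theta)$ away from this set, and only need the pull-back of $\psi$ there up to exact forms. On $(M\setminus C)\times S^m$, the vector fields $(\nabla h,s\,c\nabla\varphi)$ for $s\in[0,1]$ have no zeros, so this homotopy changes the pull-back of $\psi$ by an exact form. At $s=0$, the pull-back is $(\nabla h)^*\psi\wedge e(\nabla^{TS^m})$, by multiplicativity of the Mathai-Quillen form. Integration over $S^m$ gives $2L(\theta)$.

Theorem 3.4 now gives $\delta=0$. □

*4.3. Remark.* It follows that $T(\mathbf V;g^H)-L(\theta)+J_h\operatorname{rk}F$ is independent of $h$ and of the chart, modulo exact forms. This is a framing principle for arbitrary flat bundles; compare [I3] for the unitary case.

**4.c. Proof of Theorem 0.2.** Let $F$ carry a parallel metric. We recall the definition of $\tau$ from [G1] and [G2].

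Igusa associates to a generalised Morse function a map from $B$ to the Whitehead space $Wh(M_r(\mathbb C),U(r))$, where $r=\operatorname{rk}F$. We use the differential model of this space from [G2], Section 6, and smooth as in [G1], Section 1.f. The map then gives a stable complex $\mathbf V^{\mathrm{Ig}}$ with parallel metrics and cohomology $H$. Elementary expansions become elementary complexes, and homotopies become concordances. If $h$ is framed and $g^H$ is parallel, then by definition
$$\tau(M/B;F)^{[\ge2]}=T(\mathbf V^{\mathrm{Ig}};g^H)^{[\ge2]}.\tag{4.4}$$
For acyclic $F$, this is Igusa's original class by [G2].

We quote four properties of Igusa's map. Properties (a), (c) and (d) are found in [I2], Chapters 4 and 5, and in [I3], Sections 2 and 3. Property (b) is proved in [G2], Section 6.

(a) The map is defined for bundles of cobordisms as in Section 2. It is well defined up to homotopy and natural in $B$.

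(b) If $h$ is fibre-wise Morse, the map is homotopic to the one given by the complex of [G1].

(c) At a regular level, the complex is an extension of the complexes of the two pieces. It induces the cohomology sequence of the pair.

(d) Adding a definite quadratic form in new variables changes the map, up to homotopy, only by the corresponding shift of degrees.

For an arbitrary metric $g^H$, put
$$\delta'=\big(T(\mathbf V^{\mathrm{Ig}};g^H)-T(\mathbf V;g^H)\big)^{[\ge2]}.$$
By (1.1), this is a cohomology class independent of $g^H$. It is defined for all unitarily flat $F$, with no condition on $H$.

Properties (1) and (2) of Theorem 3.4 follow from (a), (b) and Remark 2.7. At a regular level, apply Proposition 1.4 to both complexes, using (c) and Remark 2.8. The terms $T_{\mathcal H}$ cancel, so $\delta'$ is the sum of the corresponding classes of the two pieces. This gives (3). By (d) and Section 4.b, each half of $M\times S^m$ contributes $\delta'(M,h)$, which gives (4). Hence $\delta'=0$.

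Now let $h$ be framed and let $g^H$ be parallel. The framing trivialises $T^uX$ compatibly with the birth-death points. So $J_h$ is cohomologous to $\sum_\alpha(-1)^{\operatorname{ind}\alpha}\,{}^0J(TX)|_\alpha$. Apply (4.1) to the form ${}^0J(TX)$ of a connection that is pulled back from $Z$ near $\Sigma$. This gives
$$[J_h]=\int_{M/B}e(TX)\,{}^0J(TX).$$
Since $\mathrm{ch}^{\mathrm o}(\nabla^F,g^F)=0$, Theorem 0.1 yields
$$\mathcal T(M/B;F)=\Big(\mathcal T+\widetilde{\mathrm{ch}}^{\mathrm o}(\nabla^H,g^H,g^H_{L_2})\Big)^{[\ge2]}=T(\mathbf V;g^H)^{[\ge2]}+[J_h]\operatorname{rk}F .$$
By (4.4) and $\delta'=0$, this is Theorem 0.2. □
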